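\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rem}[Th]{Remark}
\newtheorem*{PropL}{Proposition L}
\newtheorem*{PropA}{Proposition A}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tb}{\textbf}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\Gal}{Gal}

\title{Jacobi Sum Characters and CM Abelian Varieties of Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jacobi sums give rise to CM abelian varieties with $\Q$-models in arbitrarily large dimension. We determine, up to finitely many isogeny classes in total, all simple abelian varieties that come from Jacobi sums, that is, all those occurring in the cohomology of a Fermat hypersurface of any degree and any dimension. They are the factors of Jacobians of Fermat curves, together with finitely many explicit families attached to the exceptional complex reflection groups. Their CM fields have absolutely bounded index in cyclotomic fields. Their dimensions form a set of density zero, which contains a large prime $g$ exactly when $2g+1$ or $6g+1$ is prime. The main step is an analogue for Gauss sums of the Cassels--Loxton theorem on cyclotomic integers. We also show that the 37 simple CM threefolds with maximal order and rational field of moduli all occur.
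\end{abstract}

\maketitle

\section{Introduction}

Nine imaginary quadratic fields are the CM fields of elliptic curves over $\Q$. Murabayashi and Umegaki \cite{MU} treated simple abelian surfaces. For simple threefolds with maximal order and field of moduli $\Q$ there are 37 fields, by work of Chun, K{\i}l{\i}\c{c}er and Shang (see \cite{Sh} and \cite[Theorem 1.1]{KL}). Orr and Skorobogatov \cite{OS} deduced from Tsimerman's bound on Galois orbits that the list is finite in each fixed dimension. Their theorem does not describe the lists, or their behaviour as the dimension grows.

A systematic supply of examples comes from the Jacobi sum Hecke characters of Weil \cite{We} and Anderson \cite{An}, whose motives are the pieces of the cohomology of Fermat hypersurfaces. Shang \cite[Section 5]{Sh} asked which of his characters of sextic fields come from Jacobi sums. We study this question up to base change and twists of finite order, so that it becomes geometric: which abelian varieties occur in Fermat hypersurfaces? The pieces of Hodge level zero were described by Koblitz and Ogus \cite{KO}. In level one, Koblitz and Rohrlich \cite{KR} and Aoki \cite{Ao} found the simple factors coming from Fermat curves. For a bounded number of Gauss sums, closely related combinatorial problems arise from cyclic quotient singularities, which Borisov \cite{Bor} connected with integral factorial ratios. In group ring language we are asking for the elements of the Stickelberger ideal with coefficients $0$ and $1$, of which Bernard and Ku\v{c}era \cite{BK} constructed a large family.

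In this paper we answer the question for all degrees and dimensions simultaneously, up to finitely many exceptions (Theorem \ref{thm: main}). Beyond Fermat curves, the answer is given by the exceptional algebraic hypergeometric functions of Schwarz and Beukers--Heckman. We also prove that the CM fields which occur have absolutely bounded index in cyclotomic fields, and we count the dimensions (Theorems \ref{thm: all} and \ref{thm: dim}). In dimension one the index bound already implies that only finitely many imaginary quadratic fields have class number one. For the field $\Q(\zeta_p)$, under a hypothesis on its class group, we obtain the complete list of CM types with $\Q$-models (Theorem \ref{thm: cyc}). The Appendix shows that all 37 threefolds occur. Our constants are not effective, and we do not determine the finite set of exceptions.

The plan is modelled on the study of small cyclotomic integers by Cassels \cite{Ca} and Loxton \cite{Lo}: first bound the number of terms, then let the terms vary. Bajpai, Das, Kedlaya and Mello \cite{BDKM} carry out the second step in that setting by equidistribution, as we do here. The use of \cite{BH} to classify two-valued step functions is due to Rodriguez-Villegas and Bober \cite{Bo}. Bell and Bober \cite{BB} and Soundararajan \cite{So} bounded the number of terms for the step functions of a real variable attached to factorial ratios. Our main task is to bound the number of Gauss sums when the step function is known only on the units modulo an arbitrary integer. This is Proposition \tb{L}.

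\tb{Notation:} Let $G=\widehat\Z^\times=\Gal(\Q^{\rm ab}/\Q)$, with its Haar probability measure and the norm $\|\cdot\|$ of $L^2(G)$. Put $B(x)=\{x\}-\frac12$ for $x\notin\Z$, and $B(x)=0$ for $x\in\Z$. For $a\in\Q/\Z$, of order $o(a)$, define functions on $G$ by
\[
s_a(t)=B(ta),\qquad e_a(t)=e^{2\pi i ta}.
\]
They satisfy
\begin{equation}\label{eq: dist}
s_{-a}=-s_a,\qquad \sum_{kb=a}s_b=s_a\quad(k\geq1),\qquad \lan e_a,e_b\ran=\frac{\mu(o(a-b))}{\varphi(o(a-b))}.
\end{equation}
Let $\cS$ be the group generated by all the $s_a$. For a locally constant function $h$ on $G$, let $K_h$ be the fixed field of the group of translations preserving $h$. A \emph{type} is a locally constant odd function $H:G\to\{\pm\frac12\}$. The set where $H=-\frac12$ is a primitive CM type of $K_H$, and $A_H$ denotes a complex abelian variety with this CM type. It is simple, of dimension $\frac12[K_H:\Q]$. Two types give isogenous varieties exactly when they are translates of each other. Implied constants are absolute unless they are attached to a fixed sequence or carry subscripts.

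\section{Preliminaries}

We collect here the known results that we use. Let $X^n_N$ be the hypersurface $x_1^N+\dots+x_{n+2}^N=0$. We say that a simple complex abelian variety $A$ \emph{occurs} in $X^{2k+1}_N$ if $H^1(A,\Q)(-k)$ is isomorphic to a Hodge substructure of $H^{2k+1}(X_N^{2k+1},\Q)$.

\begin{Th}\label{thm: fermat}
\cite[I, Theorem 2.11 and Section 7; II, Section 6]{DM} The primitive cohomology of $X^n_N$ is the sum of eigenlines $V(\mathbf a)$ for $\mu_N^{n+2}$. They are indexed by the tuples $\mathbf a=(a_1,\dots,a_{n+2})$ of nonzero elements of $\frac1N\Z/\Z$ with sum zero, and the Hodge type $(p,q)$ of $V(\mathbf a)$ satisfies $q-p=2\sum B(a_j)$. Every Hodge class on a product of Fermat hypersurfaces and abelian varieties is absolutely Hodge.
\end{Th}

Thus, up to a constant and the usual normalization, $\sum s_{a_j}$ is the infinity type of the Jacobi sum character of $\mathbf a$. Each $s_a$ accounts for one Gauss sum.

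\begin{Lem}\label{lem: dict}
A simple abelian variety occurs in some Fermat hypersurface if and only if it is isogenous to $A_H$ for a type $H\in\cS$. If $H=\sum_{j=1}^r s_{a_j}$ with $Na_j=0$, then $A_H$ occurs in dimension at most $r-1$, and $A_H^{[\Q(\zeta_N):K_H]}$ is isogenous to a variety with a $\Q$-model.
\end{Lem}

\begin{proof}
Let $V_{\mathbf a}$ be the rational Hodge structure whose complexification is $\sum_{t\in G}V(t\mathbf a)$. It has dimension one over a cyclotomic field acting by Hodge endomorphisms, so it is isotypic. Hence it contains a twist of some $H^1(A,\Q)$ exactly when $H=\sum s_{a_j}$ is a type, and it is then a twist of the $H^1$ of a power of $A_H$.

Conversely, let $H=\sum_{j=1}^rs_{a_j}$ be a type, where we may assume all $a_j\neq0$. Since $H(1)\equiv\sum a_j-r/2 \pmod\Z$, either $r$ is odd and $\sum a_j=0$, or $r$ is even and $\sum a_j=\frac12$. In the second case we append $\frac12$ to the tuple, which is harmless because $s_{1/2}=0$. This gives an index $\mathbf a$ as in Theorem \ref{thm: fermat}.

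The projector onto $V_{\mathbf a}$ is Galois invariant, so $V_{\mathbf a}$ underlies a motive over $\Q$ for absolute Hodge cycles. Choose a power $A'$ of $A_H$, defined over $\overline\Q$, and a Hodge isomorphism $\iota:H^1(A')\to V_{\mathbf a}(k)$. It is absolutely Hodge, and hence defined over a number field. The maps $\iota^{-1}\circ{}^\sigma\iota$ give isomorphisms up to isogeny between $A'$ and its conjugates, and they satisfy the cocycle condition. By \cite[Theorem 8.2]{Ri}, such a system descends $A'$ to $\Q$ up to isogeny. Finally, $2\dim A'$ divides $\varphi(N)$.
\end{proof}

Call two disjoint $n$-element subsets $\alpha,\beta$ of $\Q/\Z$ an \emph{algebraic pair} if $t\alpha$ and $t\beta$ interlace on $\R/\Z$ for every $t\in G$. By \cite[Theorem 4.8]{BH}, this means that the hypergeometric group with these parameters is finite.

\begin{Th}\label{thm: BH}
(Schwarz; Beukers--Heckman \cite[Theorems 5.3, 5.8 and 7.1]{BH}) There is an explicit finite set $\cE$ of algebraic pairs, with $2\le n\le 8$, such that every algebraic pair satisfies one of the following, after a common translation and possibly an interchange of $\alpha$ and $\beta$:
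\begin{itemize}
\item[\tb{i)}] $n=1$;
\item[\tb{ii)}] $\alpha$ and $\beta$ are both stable under translation by $1/k$, for some $k>1$;
\item[\tb{iii)}] $\alpha=\{x:nx=a+b\}$ and $\beta=\{x:jx=a\}\cup\{x:(n-j)x=b\}$, where $0<j<n$;
\item[\tb{iv)}] $\alpha=\{x\ne0:(n+1)x=0\}$ and $\beta=\{x:jx=0\}\cup\{x:(n+1-j)x=0\}$, where $0<j\le n$ and $(j,n+1)=1$;
\item[\tb{v)}] $(\alpha,\beta)\in\cE$.
\end{itemize}
\end{Th}

The set $\cE$ consists of the tetrahedral, octahedral and icosahedral pairs and the sporadic entries of \cite[Table 8.3]{BH}. We take it to be stable under $G$ and under interchange. For an algebraic pair put
\[
H_{\alpha,\beta}=\sum_{a\in\alpha}s_a-\sum_{b\in\beta}s_b-s_\gamma,\qquad\text{where}\quad \gamma=\sum_{a\in\alpha} a-\sum_{b\in\beta} b.
\]
A type is \emph{ternary} if it equals $s_a+s_b+s_c$ with $a+b+c=0$. The ternary types are those of the simple factors of Jacobians of Fermat curves. A type is \emph{reflective} if it equals $H_{\alpha+y,\beta+y}$ with $(\alpha,\beta)\in\cE$, $y\in\Q/\Z$ and $-y\notin\alpha\cup\beta$.

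\begin{Lem}\label{lem: hyp}
If $(\alpha,\beta)$ is an algebraic pair and $0\notin\alpha\cup\beta$, then $H_{\alpha,\beta}$ is a type, and it is ternary or reflective.
\end{Lem}

\begin{proof}
Fix $t$. The step function $\sum_\alpha B(x+ta)-\sum_\beta B(x+tb)$ has jumps which are alternately $1$ and $-1$. It has mean zero, and away from the jumps it is congruent to $t\gamma$ modulo $\Z$. So $t\gamma\ne0$ and its two values are $\{t\gamma\}$ and $\{t\gamma\}-1$. In other words, away from the jumps,
\begin{equation}\label{eq: two}
\sum_{a\in\alpha} B(x+ta)-\sum_{b\in\beta} B(x+tb)-B(t\gamma)=\pm\tfrac12,
\end{equation}
and both signs occur. Taking $x=0$ shows that $H_{\alpha,\beta}$ is a type.

In case \tb{i)} it is ternary. In case \tb{ii)} it equals $H_{k\alpha,k\beta}$ by \eqref{eq: dist}, and we use induction on $n$. In cases \tb{iii)} and \tb{iv)} we have $\gamma=\frac12$. The form \tb{iii)} is preserved by translation and gives $s_{a+b}-s_a-s_b$. The translate of \tb{iv)} by $y$ gives $s_{(n+1)y}-s_{jy}-s_{(n+1-j)y}$. Both are ternary.
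\end{proof}

The last two results are needed only for Theorem \ref{thm: cyc}.

\begin{Th}\label{thm: bober}
\cite[Theorem 1.2, with Landau's criterion]{Bo} Let $\sum_{k\ge1} m_kB(kx)$ be a finite sum with $m_k\in\Z$ which equals $\pm\frac12$ almost everywhere. Up to sign and a rescaling of $x$, it is $\sum B(u_ix)-\sum B(v_jx)$, where $(u;v)$ is
\[
(a+b;\,a,b),\qquad(2a,b;\,a,2b,a-b),\qquad(2a,2b;\,a,b,a+b)
\]
for some integers $a,b$, or one of the 52 sporadic pairs of tuples tabulated in \cite{Bo}.
\end{Th}

\begin{Th}\label{thm: iwa}
(Stickelberger, Iwasawa \cite[Theorems 6.10 and 6.19]{Wa}) Let $p$ be an odd prime and $\Delta=\Gal(\Q(\zeta_p)/\Q)$. Let $\Z[\Delta]^-$ be the part of $\Z[\Delta]$ on which complex conjugation acts by $-1$, and put $\theta=\sum_t\{t/p\}\sigma_t^{-1}$. Then $I^-=\Z[\Delta]^-\cap\Z[\Delta]\theta$ annihilates the class group, and its index in $\Z[\Delta]^-$ is the relative class number $h_p^-$.
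\end{Th}

\section{Main Results}

\begin{Th}\label{thm: main}
Fix an integer $\nu\geq1$. With finitely many exceptions, every type $H$ with $\nu H\in\cS$ is ternary or reflective.

In particular, apart from finitely many isogeny classes, a simple abelian variety occurs in a Fermat hypersurface if and only if it is isogenous either to a factor of the Jacobian of a Fermat curve or to $A_H$ with $H$ reflective. The varieties of these two kinds all occur in Fermat hypersurfaces of dimension at most 15.
\end{Th}

Neither the conductor nor the dimension is fixed in this statement. The uniformity comes from the following proposition, which is proved in Section \ref{sec: L}.

\begin{PropL}
For every $R$ there is a constant $C(R)$ with the following property. If $h\in\cS$ factors through $(\Z/N\Z)^\times$ and $\|h\|\le R$, then $2h$ is a sum of at most $C(R)$ functions $s_a$ with $Na=0$.
\end{PropL}

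Once the number of terms is bounded, we can pass to a limit.

\begin{Lem}\label{lem: limit}
Let $h_i=\sum_{j=1}^r m_js_{a_{ij}}$ for $i\geq1$, with $r$ and $m_j\in\Q$ fixed. After passing to a subsequence, the following hold.
\begin{itemize}
\item[\tb{a)}] We have $a_{ij}=\ell_j(y_i)+c_j$, with fixed $c_j\in\Q/\Z$ and fixed linear forms $\ell_j:\Z^d\to\Z$. The coordinates of $y_i\in(\Q/\Z)^d$ lie in the group generated by the $a_{ij}$, and $o(\ell(y_i))\to\infty$ for every nonzero form $\ell$. The points $(t,ty_i)$, $t\in G$, become equidistributed in $G\times(\R/\Z)^d$.
\item[\tb{b)}] We have $h_i(t)=F(t,ty_i)$, where
\[
F(t,y):=\sum_jm_jB(\ell_j(y)+tc_j)=F_0(t)+\sum_{\ell\in\cP}\ \sum_{c\in\Q/\Z}n_\ell(c)B(\ell(y)+tc).
\]
Here $F_0\in\cS\otimes\Q$, the set $\cP$ consists of finitely many pairwise non-proportional primitive forms, and each $n_\ell:\Q/\Z\to\Q$ is nonzero and finitely supported. Call the hypersurfaces $\ell(y)+tc=0$ with $n_\ell(c)\neq0$ \emph{walls}. If all $h_i$ take values in a closed set, then so does $F$ away from the walls.
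\item[\tb{c)}] For each $\ell\in\cP$ there are $k\ne0$ and $c$ such that $b_{i\ell}=k\ell(y_i)+c$ satisfies $|\lan h_i,e_{b_{i\ell}}\ran|\gg1$. Conversely, if $|\lan h_i,e_{b_i}\ran|\gg1$ and $o(b_i)\to\infty$, then along a subsequence $b_i=k\ell(y_i)+c$ with fixed $k\neq0$, $\ell\in\cP$ and $c$.
\end{itemize}
\end{Lem}

\begin{proof}
By a diagonal argument we may assume that each integer relation among $a_{i1},\dots,a_{ir}$ holds either for all large $i$ or for no large $i$. The relations of the first kind form a subgroup $\Gamma$ of $\Z^r$. Write $\Z^r/\Gamma$ as the product of $\Z^d$ and a finite group. The $a_{ij}$ define homomorphisms $\Z^r/\Gamma\to\Q/\Z$, and we may assume that they all agree on the finite factor. This gives $y_i,\ell_j,c_j$. The functions $e_c(t)e^{2\pi i\ell(y)}$ span a dense space of continuous functions, so equidistribution follows from the last formula in \eqref{eq: dist}.

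For \tb{b)}, use the oddness of $B$ and the identity $B(kx+tc)=\sum_{kc'=c}B(x+tc')$. The last claim holds by equidistribution, since $F$ is continuous away from the walls.

For \tb{c)}, the summand of $F$ indexed by $\ell$ has a nonzero inner product with some $e_c(t)e^{2\pi ik\ell(y)}$, $k\neq0$. The other summands are orthogonal to this function, so equidistribution gives the first claim. For the converse, approximate $F$ in $L^2$ by finite combinations of the functions $e_c(t)e^{2\pi ik\ell(y)}$, now allowing $k=0$. By equidistribution this approximates $h_i$ for large $i$. If no subsequence has the stated form, then every $b_i-k\ell(y_i)-c$ has order tending to infinity, and \eqref{eq: dist} gives $\lan h_i,e_{b_i}\ran\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
It suffices to show that every sequence of distinct types $H_i$ with $\nu H_i\in\cS$ contains a ternary or reflective one. By Proposition \tb{L}, Lemma \ref{lem: limit} applies to a subsequence. Then $F=\pm\frac12$ away from the walls, and $\cP\neq\emptyset$ because the $H_i$ are distinct. The jump of $F$ across a wall, in the direction of increasing $\ell$, is $-n_\ell(c)$. So all nonzero values of $n_\ell$ are $\pm1$. There are two cases.

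\tb{i)} $\cP=\{\ell\}$. Let $\alpha$ and $\beta$ be the sets where $n_\ell=1$ and $n_\ell=-1$. The jumps of a two-valued function alternate in sign, so $(\alpha,\beta)$ is an algebraic pair. By \eqref{eq: two} we must have $F_0=-s_\gamma$. Thus $H_i=H_{\alpha+\ell(y_i),\beta+\ell(y_i)}$, and Lemma \ref{lem: hyp} applies for large $i$.

\tb{ii)} $|\cP|\geq2$. Restrict $F(1,\cdot)$ to a rational plane in $\R^d$ on which the forms in $\cP$ remain nonzero and pairwise non-proportional. The walls cut out a doubly periodic arrangement of lines, whose faces are bounded convex polygons. Go once around a vertex lying on $k$ lines. The $2k$ jumps alternate in sign, while the two jumps on any one line have opposite signs. Hence $k$ is odd, and so $k\geq3$.

We now argue as in Melchior's proof of the Sylvester--Gallai theorem. The numbers $f_0,f_1,f_2$ of vertices, edges and faces on the quotient torus satisfy
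\[
f_0-f_1+f_2=0,\qquad 6f_0\le 2f_1,\qquad 3f_2\le2f_1.
\]
Both inequalities must be equalities. So every face is a triangle and every vertex has degree six, and the tiling of the plane is combinatorially the regular triangular tiling. Its lines therefore fall into three families of pairwise disjoint, hence parallel, lines. Thus $|\cP|=3$. Any two adjacent triangles form a parallelogram, so the tiling is an affine image of the regular one. In particular, parallel lines are equally spaced, and they carry equal jumps because adjacent faces carry opposite values.

It follows that each $n_\ell$ is, up to sign, the indicator function of a coset of a finite subgroup. Hence
\[
F(t,y)=F_0(t)+\sum_{j=1}^3B(L_j(y)+tc'_j)
\]
with pairwise non-proportional integer forms $L_j$. Since $F$ is locally constant away from the walls, $\sum L_j=0$. Since there is a vertex on three lines, $\sum c'_j=0$. The sum over $j$ thus takes both values $\pm\frac12$ for every $t$, which forces $F_0=0$. So $H_i$ is ternary.

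The second assertion follows from Lemmas \ref{lem: dict} and \ref{lem: hyp}, since a reflective type has at most 17 terms.
\end{proof}

The next theorem applies to Jacobi sum characters of any weight. It says in particular that the Hodge level bounds both the number of Gauss sums needed and the index of the field $K_h$.

\begin{Th}\label{thm: all}
For every $R$ there is a constant $C'(R)$ such that every $h\in\cS$ with $\|h\|\le R$ can be written as $h=\sum_{j=1}^rs_{a_j}$, where for some $N$
\[
r\le C'(R),\qquad Na_j=0,\qquad[\Q(\zeta_N):K_h]\le C'(R).
\]
\end{Th}

\begin{proof}
We show that every sequence of such $h_i$ has a subsequence on which some constant works. There are $a_i\in\Q/\Z$ such that $h_i-s_{a_i}$ takes its values in $\Z$ or in $\frac12+\Z$: take the sum of the indices in any expression for $h_i$. Apply Proposition \tb{L} and Lemma \ref{lem: limit}, including $a_i$ among the $a_{ij}$ with coefficient zero. Along a subsequence, the limit function of $h_i-s_{a_i}$ takes values in a single coset of $\Z$, so its jumps are integers. The same is then true of $F$, so all $n_\ell(c)$ are integers. Now
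\[
h_i=F_0+\sum_{\ell,c} n_\ell(c)s_{\ell(y_i)+c}
\]
shows that $F_0\in\cS$. Fixing an expression for $F_0$, we get expressions for the $h_i$ with boundedly many terms. For a suitable fixed $M$, their indices are killed by $N_i=M\cdot\operatorname{lcm}_{\ell\in\cP}o(b_{i\ell})$.

Given $\delta>0$, the number $T$ of elements $b$ with $|\lan h_i,e_b\ran|\geq\delta$ is bounded. Indeed, \eqref{eq: dist} and the Cauchy--Schwarz inequality give $(T\delta)^2\le R^2T(\epsilon T+O_\epsilon(1))$ for every $\epsilon>0$. The stabilizer of $h_i$ in $(\Z/N_i\Z)^\times$ permutes these elements. So it has a subgroup of bounded index fixing every $b_{i\ell}$, and this subgroup has order at most $M$. The order of the stabilizer is $[\Q(\zeta_{N_i}):K_{h_i}]$, which is therefore bounded.
\end{proof}

\begin{Th}\label{thm: dim}
Consider the simple abelian varieties $A$ that occur in Fermat hypersurfaces.
\begin{itemize}
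\item[\tb{a)}] There is an absolute constant $C_0$ such that the CM field of $A$ has index at most $C_0$ in a cyclotomic field, and $A^s$ is isogenous to a variety with a $\Q$-model for some $1\le s\le C_0$.
\item[\tb{b)}] The number of integers $g\le x$ that are dimensions of such varieties is $x/(\log x)^{1+o(1)}$.
\item[\tb{c)}] A sufficiently large prime $g$ is such a dimension if and only if $2g+1$ or $6g+1$ is prime. In that case $A$ can be chosen with a $\Q$-model.
\end{itemize}
\end{Th}

\begin{proof}
Part \tb{a)} follows from Theorem \ref{thm: all} with $R=\frac12$ and Lemma \ref{lem: dict}. It shows that $2gs$ is a value of $\varphi$ for some $s\le C_0$. By Erd\H{o}s \cite{Er}, there are $x/(\log x)^{1+o(1)}$ values of $\varphi$ up to $x$. In the other direction, the Jacobian of $y^2=x^p+1$ is simple of dimension $(p-1)/2$ and has ternary type. This proves \tb{b)}, and it gives the required variety in \tb{c)} when $2g+1$ is prime.

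If $p=6g+1$ is prime, let $\omega$ have order three modulo $p$, and take $\mathbf a=(1,\omega,\omega^2)/p$. The corresponding type $H$ is invariant under $\omega$, so $[K_H:\Q]$ is $2$ or $2g$. For large $g$ it is $2g$, by \tb{a)}. The invariants in $V_{\mathbf a}$ of the cyclic permutation of the coordinates form a motive over $\Q$ of rank $2g$. The proof of Lemma \ref{lem: dict} then descends $A_H$ to $\Q$ up to isogeny.

Conversely, take types $H_i\in\cS$ of prime dimensions $g_i\to\infty$. Express them as in Theorem \ref{thm: all} and apply Lemma \ref{lem: limit}. The proof of Theorem \ref{thm: main} shows that $|\cP|$ is 1 or 3. Since $\varphi(N_i)$ is a bounded multiple of $g_i$, we may assume that $N_i=N_0p_i$, where $p_i=mg_i+1$ is prime and $N_0,m$ are fixed. We must show that the even number $m$ is 2 or 6.

Let $\tau_i\in G$ be congruent to 1 modulo $N_0$ and of order $m$ modulo $p_i$. Its image in the cyclic group $\Gal(K_{H_i}/\Q)$ has order at most two, so it sends $H_i$ to $\pm H_i$. Let $\eta_{i\ell}$ be the $p_i$-primary component of $\ell(y_i)$. Apply Lemma \ref{lem: limit} \tb{c)} to $\tau_ib_{i\ell}$. Along a subsequence we obtain a map $\pi:\cP\to\cP$ such that $\tau_i\eta_{i\ell}$ is a fixed rational multiple of $\eta_{i,\pi(\ell)}$. By Lemma \ref{lem: limit} \tb{a)}, the $\eta_{i\ell}$ are nonzero for large $i$, and no two of them are fixed rational multiples of each other. Since $\tau_i^{m/2}\equiv-1\pmod{p_i}$, we get $\pi^{m/2}=1$. If $\pi^j$ has a fixed point, then $\tau_i^j$ is congruent modulo $p_i$ to a fixed rational number. The $m$-th power of this number is 1, so it is $\pm1$ and $m/2$ divides $j$. Thus every orbit of $\pi$ has $m/2$ elements, and $m/2$ is 1 or 3.
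\end{proof}

The factor $\nu$ in Theorem \ref{thm: main} lets us treat varieties over $\Q$ that are not assumed to come from Jacobi sums.

\begin{Th}\label{thm: cyc}
For every integer $\nu\geq 1$ there is $p_0(\nu)$ with the following property. Let $p\geq p_0(\nu)$ be prime. Suppose that $\Q(\zeta_p)$ has an ideal class $\mathfrak c$ such that the conjugates of $\mathfrak c/\bar{\mathfrak c}$ generate a group of order at least $h_p^-/\nu$. Let $H$ be a type with $K_H=\Q(\zeta_p)$. Then $A_H$ is isogenous to a variety with a $\Q$-model if and only if one of the following holds:
\begin{itemize}
\item[\tb{i)}] $A_H$ occurs in the Fermat curve of degree $2p$;
\item[\tb{ii)}] $H$ is a translate of $\sum s_{u_i/p}-\sum s_{v_j/p}$, for one of the 52 sporadic pairs $(u;v)$ of Theorem \ref{thm: bober}.
\end{itemize}
\end{Th}

\begin{proof}
Sufficiency follows from Lemma \ref{lem: dict}. Suppose there is a $\Q$-model. Its endomorphisms are defined over the reflex field $\Q(\zeta_p)$. By the Shimura--Taniyama formula, the Frobenius at a good prime generates the reflex type norm of that prime \cite[Sections 8.5 and 13]{ST}. Hence $2\sum_tH(t)\sigma_t^{-1}\in\Z[\Delta]^-$ annihilates the class group. By the hypothesis and Theorem \ref{thm: iwa}, $I^-$ has index at most $\nu$ in the annihilator of $\mathfrak c$ in $\Z[\Delta]^-$. The elements of $I^-$ correspond to integer combinations of the $s_{u/p}$, so $2\,\nu!\,H\in\cS$.

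Now take a sequence of such types with $p\to\infty$. Apply Proposition \tb{L} with $N=p$, and then Lemma \ref{lem: limit}. The $c_j$ are killed by infinitely many primes, so they vanish. Thus $F$ does not depend on $t$, and each $n_\ell$ is invariant under $G$. In case \tb{ii)} of the proof of Theorem \ref{thm: main} this gives $2c'_j=0$, so the type is ternary with indices killed by $2p$. In case \tb{i)} of that proof, $\alpha$ and $\beta$ are stable under $G$, so $s_\gamma=0$. M\"obius inversion then gives $F=\sum m_kB(k\ell(y))$ with $m_k\in\Z$, and Theorem \ref{thm: bober} applies. The sign and the rescaling amount to a translation of $H$. Since $s_{2a}-s_a=s_{a+1/2}$, the three infinite families give ternary types with indices killed by $2p$.
\end{proof}

\begin{Rem}
The hypothesis holds with $\nu=1$ if the minus class group has odd order and is a cyclic Galois module. We do not know that it holds for infinitely many $p$ with a fixed $\nu$. None of our other results depends on it.
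\end{Rem}

\begin{Rem}
Reflective types cannot be omitted from Theorem \ref{thm: main}. Chebyshev's function
\[
P(x)=B(30x)+B(x)-B(15x)-B(10x)-B(6x)
\]
has jumps of one sign at $\frac1{30}\{1,7,11,13,17,19,23,29\}$ and of the other sign at $\frac1{30}\{0,6,10,12,15,18,20,24\}$. So $t\mapsto P(t/p)$ is a type for $p>5$, and its variety occurs in $X_p^3$. Suppose it were ternary for infinitely many $p$. Apply Lemma \ref{lem: limit} to the difference of the two expressions, and restrict to a general line. This gives $P(x)=\sum_{j=1}^3B(q_jx+c_j)$ almost everywhere, with $\sum q_j=0$ and $\sum c_j\in\Z$. For a nonzero function of this form, the jumps of one sign lie in a progression of step $1/\max|q_j|$, and no two consecutive terms of the progression are missing. Their gaps thus have at most two lengths. But both sets above have gaps $\frac2{30},\frac4{30},\frac6{30}$. So for all large $p$ the variety occurs in a Fermat threefold and in no Fermat curve.
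\end{Rem}

\section{Jacobi Sum Characters}\label{sec: L}

This section proves Proposition \tb{L}. There are two difficulties that do not arise for cyclotomic integers. First, the Fourier coefficients of $s_a$ contain the factors $L(1,\chi)$, which may be small. Second, the relation \eqref{eq: dist} at one prime moves the components of $a$ at all other primes, which prevents a direct induction on the primes. We remove the second difficulty by lifting to functions on the finite adeles $\A_f$, where the primes separate.

A ball in $\Q_p$ has \emph{level} 0 if it contains 0, and level $k\geq1$ if it is a coset of $1+p^k\Z_p$. A \emph{box} is a set
\[
X=\rho(u+N\widehat\Z)\subset\A_f,\qquad\rho\in\Q_{>0},\quad u\in\Z,\quad(u,N)=1.
\]
We call $N$ its \emph{level} and $u/N\in\Q/\Z$ its \emph{shape}. Equivalently, a box is a product of balls, almost all equal to $\Z_p$, and the ball at $p$ has level $v_p(N)$.

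A unitary character of $\A_f^\times=\Q_{>0}\times G$ is a pair $\omega=(z,\chi)$. We also regard $\chi$ as a primitive Dirichlet character, of conductor $f_\chi$. If $\omega_p$ has conductor $p^k$, normalize Tate's local zeta integral as
\[
Z_p(\psi,\omega_p)=p^{k/2}\int\psi\,\omega_p\,d^\times x\quad(k\geq1),\qquad Z_p(\psi,\omega_p)=\int\big(\psi(x)-\psi(x/p)\big)\,\omega_p(x)\,d^\times x\quad(k=0).
\]
Here $\Z_p^\times$ has volume one, and the integrals are summed over the sets $p^v\Z_p^\times$, of which finitely many contribute. The product over $p$ defines $Z(\psi;z,\chi)$, which is linear in the locally constant compactly supported function $\psi$ on $\A_f$. For the box above and $f=f_\chi$,
\begin{equation}\label{eq: Z}
Z(1_X;z,\chi)=z(\rho)\,\chi(u)\,\frac{\sqrt f}{\varphi(N)}\prod_{p|N}\big(1-z(p)\bar\chi(p)\big)\quad\text{if }f\mid N,
\end{equation}
and $Z(1_X;z,\chi)=0$ otherwise.

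The function $c_a(\chi)=Z(1_X;1,\chi)$ depends only on the shape $a$ of $X$. Subdividing $X$ shows that $\sum_{kb=a}c_b=c_a$. Let $\cU$ be the group generated by the $c_a$. We say that $x\in\cU$ has \emph{length} at most $r$ if it is a sum of at most $r$ terms $\pm c_a$.

Let $a$ have order $N$. The average of $s_a$ over the kernel of $(\Z/N\Z)^\times\to(\Z/(N/p)\Z)^\times$ is $s_{pa}/p$ if $p^2\mid N$. If $p\,\|\,N$, it is $(s_{pa}-s_{a'})/(p-1)$, where $pa'=pa$ and $o(a')=N/p$. Iterating, we find
\begin{equation}\label{eq: fourier}
\lan s_a,\chi\ran=f_\chi^{-1/2}B_{1,\bar\chi}\,c_a(\chi)\qquad\text{for odd }\chi,
\end{equation}
where $B_{1,\bar\chi}$ is the generalized Bernoulli number. Accordingly we put $w(\chi)=|B_{1,\bar\chi}|^2/f_\chi=|L(1,\chi)|^2/\pi^2$ for odd $\chi$, and $w(\chi)=1$ for even $\chi$. We give $\cU$ the Hilbert norm
\[
\|x\|^2=\sum_\chi w(\chi)|x(\chi)|^2.
\]

\begin{Lem}\label{lem: L}
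Let $X$ be a box of shape $a$ and level $N=fD$. Uniformly in $z$,
\begin{equation}\label{eq: tail}
\sum_{f_\chi=f}|Z(1_X;z,\chi)|^2\ll D^{-3/2},\qquad\sum_{f_\chi=f}w(\chi)|c_a(\chi)|^2\ll D^{-3/2}.
\end{equation}
In particular $\|c_a\|\ll1$. If $x\in\cU$ has length at most $r$, then for every set $\mathcal X$ of characters and every $\eta>0$,
\begin{equation}\label{eq: boot}
\sum_{\chi\in\mathcal X}|x(\chi)|^2\le\eta^{-1}\sum_{\chi\in\mathcal X}w(\chi)|x(\chi)|^2+O(r^2\eta^{10}).
\end{equation}
\end{Lem}

\begin{proof}
There are at most $\varphi(f)^2/f$ primitive characters modulo $f$. By \eqref{eq: Z} and $\varphi(N)\geq\varphi(f)\varphi(D)$,
\[
|Z(1_X;z,\chi)|^2\ll D^{-3/2}f/\varphi(f)^2=D^{-3/2}|c_{1/f}(\chi)|^2.
\]
Together with \eqref{eq: fourier} and $\|s_{1/f}\|\le\frac12$, this gives \eqref{eq: tail}. For \eqref{eq: boot}, split the sum according to whether $w(\chi)\geq\eta$. It is then enough to show that $\sum_\chi w(\chi)^{-10}|c_a(\chi)|^2\ll1$. By the last display, this follows from the moment bound
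\[
\sum_{f_\chi=f}|L(1,\chi)|^{-20}\ll\varphi(f)^2/f\qquad(f>1),
\]
which we prove by the usual mollifier argument. We may assume that $f$ is large.

Put $Y=f^{1/40}$ and $M(\chi)=\sum_{n\le Y}\mu(n)\chi(n)/n$. For $n,n'$ prime to $f$ we have
\begin{equation}\label{eq: orth}
\sum_{f_\chi=f}\chi(n)\bar\chi(n')=\sum_{d|(f,n-n')}\varphi(d)\mu(f/d),
\end{equation}
which is at most $|n-n'|$ in absolute value if $n\neq n'$. The Dirichlet polynomial $M^{10}$ has length $f^{1/4}$, so $\sum_{f_\chi=f}|M(\chi)|^{20}\ll\varphi(f)^2/f$. Truncating $L(1,\chi)$ at $f^{3/4}$ by the P\'olya--Vinogradov inequality gives
\[
L(1,\chi)M(\chi)=1+\sum_{Y<n\le f}\lambda_n\chi(n)/n+O(f^{-1/4}\log^2f),
\]
where $|\lambda_n|$ is at most the number of divisors of $n$. The sum over $n$ has mean square $O(Y^{-1/2})$ over all characters modulo $f$. Hence $|L(1,\chi)|^{-1}\le2|M(\chi)|$ for all but $O(f^{1-1/80})$ primitive $\chi$. For the remaining ones we use $|L(1,\chi)|\gg f^{-1/2000}$, which is classical for complex $\chi$ and is Siegel's theorem for real $\chi$ \cite[Chapter 11]{MV}.
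\end{proof}

For $m\geq1$ define a seminorm on test functions by
\[
|\psi|_m^2=\sum_{m|f_\chi}\int|Z(\psi;z,\chi)|^2\,dz,
\]
where $dz$ is the Haar probability measure. For fixed $\chi$ the numbers $\omega_p(p)$ are independent and uniformly distributed on the circle. So this Hermitian form is the tensor product of local forms $q_{p,\kappa}$ with $\kappa=v_p(m)$, which we now describe.

Consider the following tree. Its vertices of level 0 are the sets $p^v\Z_p^\times$, and its vertices of level $k\geq1$ are the cosets of $1+p^k\Z_p$ in $\Q_p^\times$. (For $p=2$, vertices of levels 0 and 1 are regarded as distinct.) An edge of level $k\geq1$ leads from a vertex of level $k-1$ to each vertex of level $k$ inside it, called a child. An edge of level 0 leads from $p^{v-1}\Z_p^\times$ to $p^v\Z_p^\times$. A vertex has $p-1$ children if its level is 0 and $p$ children otherwise, and it meets $p+1$ edges. Edges of level $k$ correspond to balls of level $k$: take the child if $k\geq1$, and $p^v\Z_p$ if $k=0$.

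Let $\nabla\psi(Y)$ be the increase of the mean value of $\psi$ along the edge corresponding to the ball $Y$. Plancherel's theorem on $\Q_p^\times$ gives
\begin{equation}\label{eq: tree}
q_{p,\kappa}(\psi)=\sum_{\text{level}(Y)\geq\kappa}\epsilon_Y|\nabla\psi(Y)|^2,
\end{equation}
where $\epsilon_Y=1$ in level 0 and $\epsilon_Y=p/(p-1)$ otherwise. The formula also holds for $\psi$ with values in a Hilbert space.

\begin{Lem}\label{lem: tree}
Let $\Lambda$ be an abelian group with a homomorphism to a Hilbert space, and let $|\cdot|$ be the induced seminorm. Let $\psi:\Q_p\to\Lambda$ be a finite $\Lambda$-combination of indicator functions of balls of level at most $k_0$. Then $\psi=\sum\lambda_Y1_Y$, a finite sum over balls of level at most $k_0$ with $\lambda_Y\in\Lambda$, where
\[
\sum_{\text{level}(Y)\geq\kappa}|\lambda_Y|^4\le\big(1+O(1/p)\big)\,q_{p,\kappa}(\psi)^2.
\]
\end{Lem}

\begin{proof}
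At each vertex $v$, choose a value of $\psi$ nearest to the mean of $\psi$ on $v$, and let $d_v$ be its distance from that mean. If $\psi$ is constant on $v$, which is the case for almost all $v$, choose that constant. Let $\lambda_Y$ be the increase of the chosen values along the edge $Y$. Then $\psi=\sum\lambda_Y1_Y$ by telescoping, and $\lambda_Y=0$ beyond level $k_0$.

From now on consider only edges of level at least $\kappa$ and vertices of level at least $\kappa-1$. Put $g_Y=|\nabla\psi(Y)|$, $g^2=\sum g_Y^2$ and $D^2=\sum d_v^2$, so that $g^2\le q_{p,\kappa}(\psi)$. Let $\delta_Y$ be the sum of $d_v$ over the two ends of $Y$. Then
\[
|\lambda_Y|\le g_Y+\delta_Y,\qquad\delta_Y\le2D,\qquad\sum\delta_Y^4\le8(p+1)D^4.
\]
If the edge $Y$ leads from $v$ to its child $v'$, then $d_v\le d_{v'}+g_Y$. Let $D_1^2$ be the sum of $d_v^2$ over all such pairs $(v,v')$. Every child has $p$ children, so Minkowski's inequality gives $D_1\le p^{-1/2}D_1+g$. Hence $D\le D_1\le4g$, which proves the lemma for bounded $p$.

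Now let $p$ be large. Let $g_0=g_{Y_0}$ be the largest of the $g_Y$, and put $E=g^2-g_0^2$. The same argument with the edge $Y_0$ left out gives $\sqrt{p-2}\,D\le D+\sqrt E$, so $D\ll\sqrt{E/p}$. By the Cauchy--Schwarz inequality,
\[
|\lambda_{Y_0}|^2\le(g_0+2D)^2\le\big(1+O(1/p)\big)\big(g_0^2+\tfrac12E\big).
\]
For the other edges we have $\sum g_Y^4\le\min(g_0^2E,E^2)$ and $\sum\delta_Y^4\ll E^2/p$. Minkowski's inequality in $\ell^4$ gives
\[
\sum_{Y\ne Y_0}|\lambda_Y|^4\le\tfrac12g_0^2E+\big(\tfrac12+O(p^{-1/4})\big)E^2\le g_0^2E+\tfrac34E^2.
\]
Since $(g_0^2+\frac12E)^2+g_0^2E+\frac34E^2=g^4$, the lemma follows.
\end{proof}

The next lemma is an adelic form of Loxton's theorem.

\begin{Lem}\label{lem: lox}
Let $m\mid M$, and let $\psi$ be an integer combination of indicator functions of boxes whose levels divide $M$. Then $\psi$ is a sum of terms $\pm1_X$, with levels dividing $M$, in which only $O(|\psi|_m^5)$ terms have level divisible by $m$.
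\end{Lem}

\begin{proof}
Let $r(\psi)$ be the least possible number of such terms. First consider the same problem on $\prod_{p\le P}\Q_p$. Starting from $|n|\le n^4$ for $n\in\Z$, apply Lemma \ref{lem: tree} to one prime at a time, taking for $\Lambda$ the group of functions of the previous coordinates. This gives
\[
r(\psi)\le\prod_{p\le P}\big(1+O(1/p)\big)\,|\psi|_m^4\ll(\log P)^{O(1)}|\psi|_m^4.
\]

In general, put $r=r(\psi)\geq1$ and $P=C_1r$, with $C_1$ a large absolute constant. Boxes whose level is not divisible by $m$ have seminorm zero, so we may assume that $\psi$ consists of the other $r$ terms. Group them as $\psi=\sum_W\psi_W\otimes1_W$, where $W$ runs over their distinct components at the primes $p>P$.

For a ball $Y$ of level at least $\kappa$, formula \eqref{eq: tree} gives $q_{p,\kappa}(1_Y)=1+O(p^{-2})$. Moreover, $\nabla1_Y$ differs from the indicator function of the edge $Y$ by a vector with entries $O(1/p)$ and $\ell^1$-norm $O(1)$. So distinct balls have inner product $O(1/p)$. The Gram matrix of the $1_W$ therefore differs from the identity by $O(1/P)$ in each entry. It has at most $r$ rows, so its eigenvalues are at least $\frac12$, and $\sum_W|\psi_W|_m^2\le2|\psi|_m^2$. Hence
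\[
r\le\sum_Wr(\psi_W)\ll(\log2r)^{O(1)}|\psi|_m^4,
\]
and $r^{4/5}\ll|\psi|_m^4$.
\end{proof}

For $x,x'\in\cU$ write $x\equiv_mx'$ if $x(\chi)=x'(\chi)$ whenever $m\mid f_\chi$. The \emph{conductors of $x$} are the numbers $f_\chi$ with $x(\chi)\neq0$. In what follows $R\geq1$.

\begin{Lem}\label{lem: short}
Let $m,M,\psi$ be as in Lemma \ref{lem: lox}, and let $x\in\cU$ satisfy $\|x\|\le R$. Put $T=\sum_{m|f_\chi}|x(\chi)|^2$. Suppose that $x\equiv_mZ(\psi;1,\cdot)$ and $|\psi|_m^2\le T+1$. Then $x\equiv_mx'$, where $x'$ is a sum of $O(R^{10})$ terms $\pm c_a$ with $m\mid o(a)\mid M$.
\end{Lem}

\begin{proof}
Lemma \ref{lem: lox} provides such an $x'$ with $r\ll(T+1)^{5/2}$ terms. If $r\geq 1$, apply \eqref{eq: boot} to $x'$, with $\mathcal X=\{\chi:m\mid f_\chi\}$ and $\eta=r^{-1/5}$. This gives $T\ll(T+1)^{1/2}R^2+1$. So $T\ll R^4$ and $r\ll R^{10}$.
\end{proof}

\begin{Lem}\label{lem: top}
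Let $x\in\cU$ satisfy $\|x\|\le R$, and suppose that all conductors of $x$ divide $M$.
\begin{itemize}
\item[\tb{a)}] Let $f$ be a conductor of $x$ which divides no other. Then $x\equiv_fx'$, where $x'$ is a sum of $O(R^{10})$ terms $\pm c_a$ with $o(a)=f$. Moreover $\sum_{f_\chi=f}w(\chi)|x(\chi)|^2\geq\delta(R)$, where $\delta(R)>0$ depends only on $R$.
\item[\tb{b)}] If all conductors of $x$ are at most $Jm$, then $x\equiv_mx'$, where $x'$ is a sum of $O_{R,J}(1)$ terms $\pm c_a$ with $m\mid o(a)\mid M$.
\end{itemize}
\end{Lem}

\begin{proof}
Write $x$ as an integer combination of the $c_a$. Let $N$ be the largest order that appears and is divisible by $f$, and let $\sum_un_uc_{u/N}$ be the corresponding part. If $N>f$, then $\sum n_u\chi(u)=0$ for every primitive $\chi$ modulo $N$. So $(n_u)$ is a rational combination of indicator functions of fibres of the maps $(\Z/N\Z)^\times\to(\Z/(N/p)\Z)^\times$. It is even an integer combination, because the quotient of $\Z[(\Z/N\Z)^\times]$ by these functions is a tensor product, over $p\mid N$, of torsion-free groups. By the relation $\sum_{pb=a}c_b=c_a$, the sum over a fibre is a combination of terms of smaller order. Repeating this, we may assume $N=f$.

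Now take $\psi=\sum n_u1_{u+f\widehat\Z}$. By \eqref{eq: Z} we have $|\psi|_f^2=T:=\sum_{f_\chi=f}|x(\chi)|^2$, and Lemma \ref{lem: short} gives $x'$. Since $x'\neq0$, Lemma \ref{lem: lox} shows that $T\gg1$. Applying \eqref{eq: boot} to $x'$, with $\eta$ small in terms of $R$, completes the proof of \tb{a)}.

For \tb{b)}, apply \tb{a)} to the largest conductor of $x$ divisible by $m$, subtract $x'$, and repeat. There are at most $J$ steps, and the norms remain $O_{R,J}(1)$ because $\|c_a\|\ll1$.
\end{proof}

The bound in \tb{b)} depends on $J$. The next lemma removes this dependence when $m$ is large.

\begin{Lem}\label{lem: lift}
Let $a_{i1},\dots,a_{ir}\in\Q/\Z$ have orders tending to infinity with $i$, where $r$ is fixed. Along a subsequence there are boxes $X_{ij}$ of shape $a_{ij}$ such that, for all $j$ and $j'$,
\[
\sum_f\Big|\sum_{f_\chi=f}\Big(\int Z(1_{X_{ij}};z,\chi)\overline{Z(1_{X_{ij'}};z,\chi)}\,dz-c_{a_{ij}}(\chi)\overline{c_{a_{ij'}}(\chi)}\Big)\Big|\longrightarrow0.
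\]
\end{Lem}

\begin{proof}
We drop the index $i$. We may assume that each relation $ka_j=k'a_{j'}$ with $k,k'\geq1$ holds either for all large $i$ or for no large $i$. Call $j$ and $j'$ equivalent if some such relation holds. The ratio $k/k'$ is then unique, because the orders tend to infinity. So we can choose fixed $q_j\in\Q_{>0}$ such that each valid relation $ka_j=k'a_{j'}$ satisfies $k/q_j=k'/q_{j'}$. Write $a_j=u_j/N_j$ in lowest terms, and put $X_j=\rho_j(u_j+N_j\widehat\Z)$ with $\rho_j=q_j/N_j$.

Only those $f$ with $N_j=fD$ and $N_{j'}=fD'$ for integers $D,D'$ contribute. By \eqref{eq: tail} and the Cauchy--Schwarz inequality, those with $\max(D,D')>D_0$ contribute $O(D_0^{-1/4})$. So we may treat $D$ and $D'$ as fixed. By \eqref{eq: Z}, the integrand summed over $\chi$ is
\[
\frac f{\varphi(N_j)\varphi(N_{j'})}\sum_{d,d'}\mu(d)\mu(d')\,z\Big(\frac{\rho_jd}{\rho_{j'}d'}\Big)\sum_{f_\chi=f}\chi(u_jd')\bar\chi(u_{j'}d),
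\]
where $d\mid D$ and $d'\mid D'$ are prime to $f$. Setting $z=1$ keeps every term, and integrating keeps those with $\rho_jd=\rho_{j'}d'$. It remains to show that the other terms tend to zero.

For such a term, $d'D/q_j\neq dD'/q_{j'}$. By the choice of the $q_j$, the order $g$ of
\[
d'Da_j-dD'a_{j'}=(u_jd'-u_{j'}d)/f
\]
tends to infinity. Evaluating \eqref{eq: orth} one prime at a time bounds the inner sum by $\dfrac{\varphi(f)^2}{f}\cdot\dfrac{g}{\varphi(g)^2}$. Hence the term tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \tb{L}]
Given $h=\sum s_{a_j}$, put $x=\sum(c_{a_j}-c_{-a_j})$. Then $x$ vanishes on even characters. By \eqref{eq: fourier}, $\|x\|=2\|h\|$, the conductors of $x$ divide $N$, and an expression $x=\sum\pm c_a$ yields $2h=\sum s_{\pm a}$. So it suffices to prove the following claim.

\emph{Let $x_i\in\cU$ be a sequence with $\|x_i\|\le R$, whose conductors divide $M_i$. Then along a subsequence, $x_i$ is a sum of boundedly many terms $\pm c_a$ with $M_ia=0$.}

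We may assume $x_i\neq0$. Let $f_i$ be the largest conductor of $x_i$. If $f_i$ is bounded along a subsequence, the claim is Lemma \ref{lem: top} \tb{b)} with $m=1$. So suppose that $f_i\to\infty$.

Fix $J$ and put $m_i=f_i/(f_i,J!)$. By Lemma \ref{lem: top} \tb{b)}, along a subsequence $x_i\equiv_{m_i}\sum_{j=1}^r\pm c_{a_{ij}}$, with $r$ fixed and $m_i\mid o(a_{ij})\mid M_i$. Since $m_i\to\infty$, Lemma \ref{lem: lift} applies, and $\psi_i=\sum_j\pm1_{X_{ij}}$ satisfies the hypotheses of Lemma \ref{lem: short} for large $i$. So $x_i\equiv_{m_i}x_i'$, where $x_i'$ has length $O(R^{10})$. This bound is independent of $J$. By a diagonal argument we may therefore let $J=J_i$ tend to infinity. For each fixed $\rho\in\Q_{>0}$ and all large $i$, the functions $x_i$ and $x_i'$ then agree on the characters of conductor $\rho f_i$. Indeed, if $\rho f_i$ is an integer, then it is divisible by $m_i$.

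Pass to a subsequence on which the number of terms of $x_i'$ is constant and, for each term $\pm c_a$, the ratio $o(a)/f_i$ either is constant or takes each value only finitely often. Let $x_i''$ be the sum of the terms of the first kind. By \eqref{eq: tail} we have two facts.
\begin{itemize}
\item[\tb{i)}] For each fixed $\rho$, the part of $x_i-x_i''$ of conductor $\rho f_i$ tends to zero in norm.
\item[\tb{ii)}] For each $\epsilon>0$ there is a finite set of $\rho$, independent of $i$, such that the part of $x_i''$ outside the conductors $\rho f_i$ has norm less than $\epsilon$.
\end{itemize}
Together they give $\lan x_i-x_i'',x_i''\ran\to0$. By \tb{i)} with $\rho=1$ and Lemma \ref{lem: top} \tb{a)}, we have $\liminf\|x_i''\|^2\geq\delta(R)$. Hence for large $i$,
\[
\|x_i-x_i''\|^2\le\|x_i\|^2-\tfrac12\delta(R).
\]
Replace $x_i$ by $x_i-x_i''$ and repeat the argument with the same $R$. The process stops after at most $2R^2/\delta(R)$ steps, which proves the claim.
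\end{proof}

\section{Future Directions}

The first problem is to list the exceptions in Theorem \ref{thm: main} for $\nu=1$. Our proof uses Siegel's theorem in Lemma \ref{lem: L}, and it repeatedly passes to subsequences. An effective form of the recently announced exclusion of Landau--Siegel zeros \cite{OA} would replace the former. Making the latter quantitative with usable constants appears to need more work.

We also have not classified all simple CM abelian varieties over $\Q$. A $\Q$-model forces the reflex type to annihilate the class group, and the annihilator can be larger than the Stickelberger ideal. The CM field need not be abelian either. We ask whether all but finitely many isogeny classes with a $\Q$-model nevertheless occur in Fermat hypersurfaces. By Theorem \ref{thm: dim}, this would imply that for almost every $g$ there is no absolutely simple CM abelian variety of dimension $g$ over $\Q$.

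Finally, Theorem \ref{thm: all} and Lemma \ref{lem: limit} apply in every Hodge level. In level two they lead to step functions with three values, and it would be interesting to find the list that replaces $\cE$.

\section*{Appendix}

Let $K$ be one of the 37 cyclic sextic fields in \cite[Tables 1--4]{Sh}, with quadratic subfield $k$ and cubic subfield $K^+$. We use the following data from \cite[Section 4 and Appendix]{Sh}. The field $k$ has class number one, and the relative class number $h^-$ of $K$ is 1 or 4. When $h^-=4$, the prime $q$ that ramifies in $k$ splits completely in $K^+$. We do not use the assertion of \cite{Sh} that nine of the threefolds have no $\Q$-model; by \cite[Theorem 1.1]{KL}, all 37 have one.

\begin{PropA}
Every simple abelian threefold with CM by one of these 37 fields occurs in a Fermat hypersurface.
\end{PropA}

\begin{proof}
Let $\sigma$ generate $\Delta=\Gal(K/\Q)$. The types with $K_H=K$ are the translates of the function $H$ equal to $\frac12$ on $1,\sigma,\sigma^2$ and to $-\frac12$ elsewhere. We must show that $H\in\cS$. For $K=\Q(\zeta_N)$ with $N=7$ or 9, the function $2s_{1/N}-s_{2/N}$ is such a type. In the other cases every root of unity of $K$ lies in $k$.

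The odd functions on $\Delta$ with values all in $\Z$, or all in $\frac12+\Z$, form a free module over $\mathcal R=\Z[\sigma]/(\sigma^3+1)$ with generator $H$. Let $I$ be the ideal of those $r\in\mathcal R$ with $rH\in\cS$. The function $(\sigma^2-\sigma+1)H$ is a type of $k$. It lies in $\cS$ by Dirichlet's class number formula, since $k$ has class number one. So it suffices to find an element of $I$ which is a unit in $\mathcal R/(\sigma^2-\sigma+1)=\Z[\zeta_6]$.

Let $\chi$ be a character of $\Delta$ of order six, and put $\lambda(h)=\sum_\Delta h\chi$. Then $|\lambda(H)|=2$. Suppose $h=\sum s_{a_j}$ factors through $\Delta$, and put $a=\sum a_j$. Since $h(t)-ta$ is constant modulo $\Z$, the root of unity $e^{2\pi ia}$ lies in $K$, hence in $k$. Therefore $h-s_a\in\mathcal RH$ and $\lambda(h-s_a)=\lambda(h)$. It thus suffices to find such an $h$ with $|\lambda(h)|=2$.

Let $\theta=\sum_{\chi(u)=1}s_{u/f_\chi}$, so that $\lambda(\theta)=B_{1,\chi}$. The Hasse unit index of a cyclic CM field is one, so the analytic class number formula gives $|B_{1,\chi}|^2=4h^-$. If $h^-=1$, take $h=\theta$.

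If $h^-=4$, we show that $\theta/2\in\cS$. The conductor $m$ of $k$ is a power of $q$, and it is prime to the conductor $m^+$ of $K^+$. So $\theta$ is a translate of $\sum_{u\in U}\sum_{c\in C}s_{u/m+c}$. Here $U\subset(\Z/m\Z)^\times$ is the subgroup fixing $k$, and $C$ is the orbit of $1/m^+$ under the subgroup fixing $K^+$. The set $C$ is stable under $-1$ and $q$. Write $C=C^+\sqcup(-C^+)$. Since $(\Z/m\Z)^\times=U\sqcup(-U)$, the relations \eqref{eq: dist} give
\[
\sum_{u\in U}\sum_{c\in C}s_{u/m+c}=2\sum_{u\in U}\sum_{c\in C^+}s_{u/m+c}-\sum_{c\in C^+}\big(s_{mc}-s_{(m/q)c}\big).
\]
Both $mC^+$ and $(m/q)C^+$ are systems of representatives for $C$ modulo sign. So the last sum lies in $2\cS$, and we may take $h=\theta/2$.
\end{proof}

\end{document}
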